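\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Hlem}[thm]{Holonomy Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title{Nef line bundles without sections on surfaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$, a smooth rational surface over a finite field of
characteristic $p$ is constructed, together with a nef line bundle no positive
power of which has a section. This disproves two conjectures formulated by
Langer and answers a question of Moriwaki. Contracting finitely many curves
gives a strictly nef line bundle of self-intersection zero on a normal
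projective surface. So an analogue of Mumford's example exists over finite
fields, and Keel's question has a negative answer for normal surfaces. The line
bundle is invariant under a purely inseparable endomorphism. A section would
give a closed leaf of the foliation defined by this endomorphism, and such a
leaf is excluded by computing the holonomy along periodic orbits.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent
A nef line bundle $L$ has a Kodaira-Iitaka dimension $\kappa(L)$, a numerical
dimension $\nu(L)$ and a nef dimension, and already on surfaces the three
numbers may differ. Eckl \cite{Eck04} proposed to explain this by foliations
along whose leaves $L$ is numerically trivial. He tested the idea on three
complex surfaces.

The first is Mumford's ruled surface \cite[I, Example 10.6]{Har70}, built from
a general unitary representation of the fundamental group of a curve. Its
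tautological bundle is \textbf{strictly nef}, that is, of positive degree on
every curve, and has self-intersection zero. Hence $\kappa=-\infty$, $\nu=1$,
and the nef dimension is $2$. The foliation comes from the flat structure, and
its holonomy is too large to allow a closed leaf. The other two surfaces are
the ruled surface of \cite{DPS94} and the plane blown up in nine points. There
the line bundle has a section.

None of these constructions gives $\kappa=-\infty$ over $\Fb$, where
numerically trivial line bundles are torsion and finitely generated linear
groups are finite. In fact nef line bundles over this field behave unusually
well. On surfaces, those with $L^2>0$ are semiample by a theorem of Artin
\cite{Art62}, which was extended by Keel \cite{Kee99}. Totaro \cite{Tot09}
showed that this fails for $L^2=0$, but his line bundles are effective, with
$\kappa=0$. Two problems remained.

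\begin{itemize}
\item[(A)] Does every nef line bundle on a smooth projective surface over $\Fb$
have a positive power with a section? Langer formulated this as a conjecture.
He showed that it is equivalent to the conjecture that pseudo-effective
$\mathbb{Q}$-divisors on such surfaces are $\mathbb{Q}$-linearly equivalent to
effective ones \cite[Conjectures 1.8 and 1.9, Lemma 1.10]{Lan13}. Moriwaki asked
the latter question in every dimension, as a geometric analogue of Dirichlet's
unit theorem \cite[Question 0.2]{Mor13}.

\item[(B)] Is every strictly nef line bundle on a projective surface over $\Fb$
ample? Keel asked this for smooth surfaces \cite[Question 0.9]{Kee03}. The
version for normal surfaces is \cite[Question 0.3]{Mor13}.
\end{itemize}

\noindent
Positive answers are known on $\PP^1$-bundles over curves \cite{BS11,Mor13} and
on abelian surfaces \cite{Mor13}. Langer \cite{Lan11} found cohomological
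restrictions on a possible counterexample. The main result of this paper answers
(A), and answers (B) for normal surfaces.

\begin{thm}\label{main-thm}
Let $p$ be any prime.
\begin{itemize}
\item[(i)] There are a smooth projective rational surface $\widetilde X$ over
$\Fb$ and a nef line bundle $\widetilde L$ on it such that
$H^0(\widetilde X,\widetilde L^{\otimes j})=0$ for all $j\geq1$.
\item[(ii)] There are a normal projective rational surface $\overline X$ over
$\Fb$ and a line bundle $\overline L$ on it such that $\overline L^2=0$ and
$\overline L.\Gamma>0$ for every curve $\Gamma\subset\overline X$.
\end{itemize}
The pair in (i) is defined over $\F_p$ if $p$ is odd, and over $\F_4$ if $p=2$.
\end{thm}

\begin{cor}\label{bir-cor}
Every integral surface over $\Fb$ is birational to a smooth projective surface
with a nef line bundle of Kodaira-Iitaka dimension $-\infty$, and to a normal
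projective surface with a strictly nef line bundle that is not ample.
\end{cor}

\noindent
The surface $\overline X$ is singular, and $\widetilde L$ has degree zero on
finitely many curves. So Keel's question for smooth surfaces is not decided here.

The examples are explicit. They are weighted blow-ups of $\PP^1\times\PP^1$ on
which a map
\[ g(x,y)=\bigl(y,\;R(y)/x^q\bigr) \]
becomes a finite morphism. Here $q$ is a power of $p$ and $R$ is a rational
function of degree $q+1$. For odd $p$ and suitable $q$ one takes
\[ R(y)=-\frac{(y-1)^{q+1}}{(y^2-2y-1)^{(q+1)/2}}, \]
and for $p=3$ the value $q=9$ works. The map $g^*$ has the eigenvalues $1$ and
$q$ on the N\'eron-Severi space. They belong to two nef classes $L$ and $M$ of
self-intersection zero, and these classes are integral because the eigenvalues
are (section~\ref{surf-sec}).

The kernel of $dg$ is the foliation $dy=0$, which plays the part of Eckl's nef
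foliation. A section of a power of $L$ would produce a $g$-invariant curve $C$
tangent to it. Along a periodic orbit, $g$ acts on transversals to the foliation
by invertible power series. The equation of $C$ has to be compatible with this
holonomy (section~\ref{hol-sec}). In contrast to Mumford's example the holonomy
is not projective, and its first few coefficients at one or two orbits rule out
$C$ (section~\ref{ex-sec}).

Several ingredients come from elsewhere. With $q$ replaced by $1$, the map $g$ is
a QRT map \cite{QRT88}, and the choice of $R$ is a Frobenius-twisted form of
singularity confinement \cite{GRP91}. The endomorphism imitates the partial
Frobenius of moduli spaces of shtukas \cite{Dri87} and of Hilbert modular
surfaces (see \cite{GHS22}). On the latter, the partial Hasse invariants are
sections of the kind that has to be avoided here. Obtaining nef classes as
leading eigenvectors is standard in surface dynamics \cite{DF01}.

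\section{Surfaces with a partial Frobenius}\label{surf-sec}

\subsection{The construction}\label{constr-ssec}

\noindent
Throughout, $k=\Fb$. Fix the following data:
\[
\begin{array}{lll}
r=1, & b=2 & \text{if $p$ is odd},\\
r=4, & b\in\F_4\setminus\F_2 & \text{if $p=2$}.
\end{array}
\]
Put $d=r+1$ and $a=1-b$. Then $p\nmid d$, $ab\neq0$ and $a^r=a$. Let
\[ P(x)=(x-1)^d-b=x^{r+1}-x^r-x+a,\qquad S(x)=\frac{(x-1)^d}{P(x)}. \]
The polynomial $P$ has $d$ distinct roots, different from $0$ and $1$, and
\begin{equation}\label{recip-eq}
x^dP(a/x)=aP(x).
\end{equation}

\begin{Def}
Let $\F\subset k$ be a finite field containing $b$. A power $q\geq8$ of $p$ is
\textbf{admissible} for $\F$ iff $q\equiv r$ modulo $d\cdot|\F^*|$.
\end{Def}

\noindent
Admissible powers exist, since $r$ is a power of $p$ and the modulus is prime to
$p$. The field $\F$ will be chosen in section~\ref{ex-sec}. Fix an admissible
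$q$ and write
\[ n=q+1=md. \]
Then $m\equiv1$ modulo $|\F^*|$, so
\begin{equation}\label{adm-eq}
t^m=t\quad\text{and}\quad t^q=t^r\qquad\text{for all }t\in\F.
\end{equation}
In particular $P\in\F_q[x]$. Define
\[ R(x)=aS(x)^m=\frac{a(x-1)^n}{P(x)^m}. \]
Using $a^m=a$, the formula $R=a(1-b(x-1)^{-d})^{-m}$, and $n\equiv1 \bmod p$,
one finds
\begin{equation}\label{R-eq}
R=1+O(x)\ \text{ at }0,\qquad R=a+O(x^{-d})\ \text{ at }\infty,\qquad
\frac{R'}{R}=\frac{-b}{(x-1)P}.
\end{equation}

On $Q=\PP^1\times\PP^1$ consider
\[ \iota(x,y)=(y,x^q),\qquad \sigma(x,y)=(x,R(x)/y),\qquad
   g=\sigma\circ\iota. \]
So $\iota^2$ is the $q$-Frobenius, $\sigma$ is a birational involution, and
$g(x,y)=(y,R(y)/x^q)$. Let $I$ and $I'=\iota^*I$ be the ideal sheaves of finite
colength given by the following table, in which $t$ runs through the roots of
$P$:
\[
\begin{array}{lll}
I: & \bigl((x-1)^n,\,y\bigr)\ \text{at }(1,0), &
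     \bigl(P(x)^m,\,y^{-1}\bigr)\ \text{at }(t,\infty),\\[2pt]
I': & \bigl((y-1)^n,\,x^q\bigr)\ \text{at }(0,1), &
     \bigl(P(y)^m,\,x^{-q}\bigr)\ \text{at }(\infty,t).
\end{array}
\]
Let $\pi:X\to Q$ be the normalized blow-up of $I\cdot I'$. The ideals are
monomial in local coordinates. Hence $X$ has only toric singularities and is
$\mathbb{Q}$-factorial. Define Cartier divisors $E,E'$ by
$I\mathcal{O}_X=\mathcal{O}_X(-E)$ and $I'\mathcal{O}_X=\mathcal{O}_X(-E')$. Let
$H_x$ and $H_y$ be the pull backs of the classes of the fibers
$x=\mathrm{const}$ and $y=\mathrm{const}$. They are orthogonal to $E$ and $E'$.
The multiplicities of the ideals give
\[ E^2=-2n,\qquad E'^2=-2nq,\qquad E.E'=0. \]

\begin{prop}\label{lift-prop}
The map $\sigma$ lifts to an automorphism of $X$. The maps $\iota$ and $g$ lift
to finite purely inseparable endomorphisms of degree $q$. On divisor classes,
\begin{gather*}
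\iota^*H_x=H_y,\qquad \iota^*H_y=qH_x,\qquad \iota^*E=E',\qquad \iota^*E'=qE,\\
\sigma^*H_y=H_y+nH_x-E,\qquad \sigma^*E'=E'.
\end{gather*}
\end{prop}
\begin{proof}
Since $I$ is defined over $\F_q$, the ideal $\iota^*I'$ is generated by the
$q$-th powers of the elements of $I$. On $X$ it therefore becomes
$\mathcal{O}_X(-qE)$. By the universal properties of blow-up and normalization,
$\iota$ lifts, and the first row of formulas holds. The square of the lift is the
Frobenius of $X$, so the lift is finite and purely inseparable.

The function $y'=R(x)/y$ is given by a pencil of bidegree $(n,1)$ with base ideal
$I$. So the blow-up of $I$ is the closure of $\{yy'=R(x)\}$ in $(\PP^1)^3$. On it,
$\sigma$ acts by exchanging $y$ and $y'$, and the fibers of $y'$ have class
$nH_x+H_y-E$.

It remains to show that $\sigma^*I'$ and $I'$ generate the same ideal on $X$. As
$X$ is normal and $I'\mathcal{O}_X$ is invertible, it suffices that they have the
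same value under every valuation $v$. By \eqref{recip-eq} and \eqref{R-eq},
$\sigma$ permutes the points where $I'$ is nontrivial. Near these points
\[ \sigma^*(y-1)=-\frac{y-1}{y}+O(x),\qquad
   \sigma^*P(y)=\frac{aP(y)}{y^d}+O(x^{-d}), \]
respectively. So in both cases $I'=(f^s,u^q)$ and
$\sigma^*I'=(\tilde f^s,u^q)$, where $u=x^{\pm1}$ and
$\tilde f\equiv\mathrm{unit}\cdot f$ modulo $u^{n/s}$. If $s\,v(f)<n\,v(u)$, then
$v(\tilde f)=v(f)$. Otherwise both ideals have the value $q\,v(u)$, because
$n>q$.
\end{proof}

\subsection{Two nef line bundles}

\noindent
Put $A=nH_x-E$ and $B=nH_y-E'$, and define
\[ L=qA+B,\qquad M=A+B. \]

\begin{prop}\label{nef-prop}
The line bundles $L$ and $M$ are nef, and
\[ g^*L=L,\qquad g^*M=qM,\qquad L^2=M^2=0,\qquad L.M=n(q-1)^2. \]
\end{prop}
\begin{proof}
By Proposition~\ref{lift-prop}, $A=\sigma^*H_y-H_y$. Hence $\sigma^*A=-A$ and
$\sigma^*B=B+nA$. Moreover $\iota^*A=B$ and $\iota^*B=qA$. This gives
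\[ g^*A=-B,\qquad g^*B=qA+nB,\qquad L=\iota^*M. \]
The stated equalities follow, using $A^2=-2n$, $A.B=n^2$ and $B^2=-2nq$.

By the Hodge index theorem, the orthogonal complement $W$ of $L$ and $M$ in
$N^1(X)_{\mathbb{R}}$ is negative definite. The map $g^*$ multiplies the
intersection form by $q$. So it preserves $W$ and multiplies lengths in $W$ by
$\sqrt q$. Write $H_x=sM+s'L+Z$ with $Z\in W$. Then $s>0$, because $H_x.L=n$.
The nef classes $q^{-j}(g^j)^*H_x$ converge to $sM$. Hence $M$ is nef, and so is
$L=\iota^*M$.
\end{proof}

\subsection{Numerically trivial curves}

\noindent
Call an irreducible curve $\Gamma\subset X$ \textbf{numerically trivial} iff
$L.\Gamma=0$. Let $D$ be the union of the strict transforms of the four lines
$x=0$, $x=\infty$, $y=0$, $y=\infty$. Each of them has degree $0$ with respect to
$A$ and $B$. So their classes lie in $W$, and they are numerically trivial with
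negative self-intersection.

The strict transform of any other fiber $x=\mathrm{const}$ has $L$-degree $1$ or
$n$. For any other fiber $y=\mathrm{const}$ the degree is $q^2$ or $qn$. Also $L$
has positive degree on the $\pi$-exceptional curves. Thus $x$ and $y$ are both
nonconstant on a numerically trivial curve not contained in $D$.

\begin{lem}\label{neg-lem}
A numerically trivial curve with negative self-intersection lies in $D$.
\end{lem}
\begin{proof}
Such curves give nonzero vectors in the negative definite space
$L^\perp/\mathbb{R}L$, with pairwise nonnegative products. Hence there are only
finitely many of them. The map $g$ permutes them, and it preserves $D$. Suppose
that $\Gamma\not\subset D$ is one of them, and let $g^N(\Gamma)=\Gamma$. Comparing
self-intersections gives $(g^N)^*\Gamma=q^{N/2}\Gamma$. So
$g^N:\Gamma\to\Gamma$ is purely inseparable of degree $q^{N/2}$.

The functions $f_j=(x\circ g^j)|_\Gamma$ are nonconstant and satisfy
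\[ f_{j-1}^q\,f_{j+1}=R(f_j). \]
Let $s_j$ be the inseparable degree of $f_j$, that is, the largest power of $p$
such that $f_j$ is an $s_j$-th power in $k(\Gamma)$. Then
$s_{j+N}=q^{N/2}s_j$, so $s_j<qs_{j-1}$ for some $j$. By \eqref{R-eq} the function
$R$ is separable, so $R(f_j)$ has inseparable degree $s_j$. The displayed
relation forces $s_{j+1}=s_j$. In particular $s_{j+1}<qs_j$, and by induction the
sequence is constant from $j$ on. This is a contradiction.
\end{proof}

\begin{lem}\label{inv-lem}
Suppose that some numerically trivial curve is not contained in $D$. Then there
is a nonzero reduced curve $C\subset X$, numerically proportional to $L$ and
disjoint from $D$, such that $g^*C=C$ as divisors.
\end{lem}
\begin{proof}
Let $\Gamma$ be such a curve. By Lemma~\ref{neg-lem} and the Hodge index theorem,
it is numerically a multiple of $L$. So all the divisors $(g^j)^*\Gamma$ have the
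same numerical class. Each is a multiple of an irreducible non-exceptional curve.
Their images in $Q$ have a fixed bidegree and are defined over a fixed finite
field, so only finitely many of them are distinct.

Since $g^*$ is injective on divisors, there is a least $N\geq1$ with
$(g^N)^*\Gamma=\Gamma$. The divisors $(g^j)^*\Gamma$ with $0\leq j<N$ are then
reduced and distinct. Their sum $C$ has the required properties: it has no
component in $D$, and $C.D=0$.
\end{proof}

\section{Closed leaves and holonomy}\label{hol-sec}

\noindent
In sections~\ref{eq-ssec} and~\ref{hol-ssec}, assume that a curve $C$ as in
Lemma~\ref{inv-lem} exists. Let $F\in k[x,y]$ be a reduced equation of $\pi(C)$,
and put $\ell=\deg_yF=C.H_x$.

\subsection{The equation of an invariant curve}\label{eq-ssec}

\begin{prop}\label{FE-prop}
The number $\ell$ is divisible by $d$ and prime to $p$. The polynomial $F$ lies
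in $k[x^q,y]$, and for some $\lambda\in k^*$
\begin{equation}\label{FE-eq}
F\bigl(y,R(y)/x^q\bigr)=
\lambda\Bigl(\frac{y-1}{x}\Bigr)^{q\ell}P(y)^{-\ell/d}\,F(x,y).
\end{equation}
\end{prop}
\begin{proof}
As $L.H_x=n$, the class of $C$ is $\frac{\ell}{n}L$. The intersection form on
exceptional divisors is negative definite, so
\[ \pi^*\pi(C)=C+\tfrac{\ell}{n}(qE+E'). \]
Since $g^*C=C$, the quotient $(F\circ g)/F$ is a unit on the subset
$xy(y-1)P(y)\neq0$ of the affine plane. It is therefore determined, up to a
constant, by its orders along the removed lines. None of these lines is a
component of $\pi(C)$.

The order is $-q\ell$ along $x=0$, and it is $0$ along $y=0$. The line $y=1$ is
sent to the point $(1,0)$ of $Q$, and $g^*I$ has order $n$ along it. So the order
there is $\frac{\ell q}{n}\cdot n=q\ell$. If $P(t)=0$, the line $y=t$ is sent to
$(t,\infty)$, where $\pi(C)$ has the local equation $F/y^\ell$. Along this line
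$g^*I$ has order $m$, and $y\circ g$ has order $-m$. So the order of $F\circ g$ is
$\frac{\ell q}{n}m-\ell m=-\ell/d$.

This proves $d\mid\ell$ and \eqref{FE-eq}. Solving \eqref{FE-eq} for $F(x,y)$
shows that $F\in k[x^q,y]$.

Suppose that $p\mid\ell$. Then \eqref{FE-eq} shows that the form $\theta=dF/F$
satisfies $g^*\theta=\theta$. It is regular at $(0,0)$, because $C$ does not meet
$D$. The map $g$ permutes the four points with $x,y\in\{0,\infty\}$ cyclically.
In the local coordinates $u=x^{\pm1}$, $v=y^{\pm1}$ at these points it has the
form $(u,v)\mapsto(v,\mathrm{unit}\cdot u^q)$. Hence $g^4$ fixes $(0,0)$ and pulls
the maximal ideal $\mathfrak m$ back into $\mathfrak m^2$. By iteration,
$\theta$ vanishes to infinite order at $(0,0)$. So $dF=0$ and $F$ is a $p$-th
power, which is impossible for a reduced equation.
\end{proof}

\noindent
In particular $\partial F/\partial x=0$. Thus $C$ is a union of closed leaves of
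the foliation $\ker dg$, and the vertical lines serve as transversals.

\subsection{Holonomy along periodic orbits}\label{hol-ssec}

\begin{Def}
An \textbf{orbit of period $N$} is a sequence $(x_i)_{i\in\mathbb{Z}/N}$ in $k$
such that $x_i(x_i-1)P(x_i)\neq0$ and $x_{i-1}^r\,x_{i+1}=aS(x_i)$ for all $i$.
\end{Def}

\noindent
This notion does not involve $q$. If all $x_i$ lie in $\F$, then
\eqref{adm-eq} gives $g(x_{i-1},x_i)=(x_i,x_{i+1})$. Put
\begin{equation}\label{mu-eq}
c_i=\frac{1}{x_i-1},\qquad w_i=1+c_i,\qquad
\mu_i=-\frac{b\,c_i^d\,w_i}{1-bc_i^d}.
\end{equation}
Parametrize the vertical line through $(x_{i-1},x_i)$ by $y=x_i/(1-\zeta)$, and
define $\phi_i\in\zeta k[[\zeta]]$ by
\begin{equation}\label{phidef-eq}
(1-\phi_i)^d=S(x_i)/S(y).
\end{equation}
One has $1/S(y)=1-b(y-1)^{-d}$ and
$y-1=(x_i-1)(1+c_i\zeta)/(1-\zeta)$. So \eqref{phidef-eq} is equivalent to
\begin{equation}\label{phi-eq}
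1-(1-\phi_i)^d=\frac{\mu_i}{w_i}\bigl(1-(1-w_i\eta)^d\bigr),
\qquad \eta=\frac{\zeta}{1+c_i\zeta}.
\end{equation}
In particular $\phi_i'(0)=\mu_i$. Starting from $\zeta_0=\zeta$, set
$\zeta_{i+1}=\phi_i(\zeta_i)$. The \textbf{holonomy} of the orbit is the pair of
power series
\[ \phi=\zeta_N,\qquad J=\prod_{i=0}^{N-1}(1+c_i\zeta_i). \]
It does not depend on $q$ either.

\begin{Hlem}\label{hol-lem}
For every orbit with entries in $\F$ there is a series $h\in k[[\zeta]]$ of order
$e\in\{0,1\}$ such that
\[ h(\phi)\,J^\ell\equiv\mathrm{const}\cdot h \pmod{\zeta^q}. \]
If $\phi'(0)=1$, then
\begin{equation}\label{hol-eq}
\frac{h(\phi)}{h}\,J^\ell\equiv1\pmod{\zeta^6}.
\end{equation}
\end{Hlem}
\begin{proof}
Put $h_i(\zeta)=(1-\zeta)^\ell F\bigl(x_{i-1},x_i/(1-\zeta)\bigr)$. Substitute
$x=x_{i-1}$ and $y=x_i/(1-\zeta)$ in \eqref{FE-eq}. Modulo $\zeta^q$ every $q$-th
power is constant. By \eqref{adm-eq} and \eqref{phidef-eq},
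\[ \frac{R(y)}{x_{i-1}^q}=\frac{x_{i+1}}{(1-\phi_i)^{q+1}}
   \equiv\frac{x_{i+1}}{1-\phi_i},\qquad
   \frac{P(y)}{P(x_i)}=\Bigl(\frac{(1+c_i\zeta)(1-\phi_i)}{1-\zeta}\Bigr)^d. \]
Since $F\in k[x^q,y]$, the first argument of $F$ on the left of \eqref{FE-eq} may
be replaced by $x_i$. The result is
\[ h_{i+1}(\phi_i)\,(1+c_i\zeta)^\ell\equiv\lambda_i\,h_i\pmod{\zeta^q},
   \qquad\lambda_i\in k^*. \]
Going once around the orbit gives the first congruence, with $h=h_0$.

To bound the order of $h$, let $\Sigma$ be the subscheme of the affine plane
defined by $F$ and $F_y=\partial F/\partial y$. It is finite, because $F$ is
reduced and $\partial F/\partial x=0$. Moreover
\[ \frac{\partial}{\partial y}(F\circ g)=(F_y\circ g)\cdot R'(y)/x^q. \]
At the points of the orbit, $R'(y)/x^q$ and $(F\circ g)/F$ are units, by
\eqref{R-eq} and \eqref{FE-eq}. So near these points $g^{-1}(\Sigma)=\Sigma$ as
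schemes. The map $g$ is bijective, and it is flat of degree $q$ there. Hence the
length of $\Sigma$ at a point of the orbit is $q$ times its length at the next
point. By periodicity all these lengths are zero, and $e\leq1$.

If $\phi'(0)=1$, the leading coefficients show that the constant is $1$. Dividing
by $h$ loses at most one power of $\zeta$, and $q\geq8$.
\end{proof}

\noindent
Note that $h$ and $e$ depend on the orbit, whereas $\ell$ does not.

\subsection{Orbits of period three}

\begin{lem}\label{three-lem}
Let $c_0,c_1,c_2\in k^*$, and put $w_i=1+c_i$. Suppose that
\begin{equation}\label{three-eq}
w_0w_1w_2=1-\frac1b,\qquad c_2+v_0c_0+v_0v_1c_1=0,
\qquad\text{where } v_i=w_i^{r-1}.
\end{equation}
Then $x_i=w_i/c_i$ is an orbit of period three, and
\[ \mu_i=\frac{v_{i-1}\,c_i^{r+1}}{c_{i-1}^r\,c_{i+1}}. \]
In particular $\phi'(0)=\mu_0\mu_1\mu_2=1$.
\end{lem}
\begin{proof}
Put $K=1-1/b=-a/b$. Then $v_0v_1v_2=K^{r-1}=1$. So multiplying the second
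equation of \eqref{three-eq} by $v_2$ shifts its indices cyclically, and it is
enough to treat $i=1$. Using $c_i^r=w_i^r-1$, one computes
\begin{align*}
\tfrac1b\bigl[(1-bc_1^{r+1})w_0^rw_2-a\,c_0^rc_2\bigr]
 &=w_0^rw_2\,(w_1^r+w_1-w_1^{r+1})+K(1-w_0^r-w_2)\\
 &=-K\,(v_0v_1c_1+v_0c_0+c_2)=0.
\end{align*}
Thus $1/S(x_1)=1-bc_1^d=a/(x_0^rx_2)$, which is the orbit equation. Substituting
this value in \eqref{mu-eq} gives the formula for $\mu_1$.
\end{proof}

\section{Surface examples}\label{ex-sec}

\noindent
The following statement contains the results of the introduction, as will be
shown in section~\ref{end-ssec}.

\begin{thm}\label{curves-thm}
For every $p$ there is a finite field $\F$ such that, for every $q$ admissible
for $\F$, the only numerically trivial curves on $X$ are the four components of
$D$.
\end{thm}

\noindent
In each characteristic the orbits are chosen first, and $\F$ is generated by
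their entries and by $b$. If the conclusion failed for some admissible $q$, then
Lemma~\ref{inv-lem} would provide a curve $C$. By section~\ref{hol-sec} there
would be one integer $\ell$, prime to $p$, for which the Holonomy Lemma holds at
all the chosen orbits. It remains to contradict this. The expansions of
\eqref{phi-eq} used below are derived in the Appendix.

\subsection{Characteristic three}

\noindent
The constant sequence $x_0=-1$ is an orbit of period one, with $c_0=1$, $w_0=2$
and $\mu_0=1$. The constant term $c_0+\frac12(w_0-\mu_0)$ in \eqref{odd-eq}
vanishes. Hence
\[ \phi=\zeta+O(\zeta^3),\qquad J=1+\zeta. \]
It follows that $h(\phi)/h=1+O(\zeta^2)$. The coefficient of $\zeta$ in
\eqref{hol-eq} then gives $3\mid\ell$, a contradiction. Here $\F=\F_3$, and $q=9$
is admissible.

\subsection{Characteristic at least five}

\noindent
Now \eqref{three-eq} reads $w_0w_1w_2=\frac12$ and $c_0+c_1+c_2=0$. Two solutions
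are compared. Write $Z_i=1/\zeta_i$.

\smallskip
\noindent\textit{First orbit.}
Take $(c_0,c_1,c_2)=(-\frac12,-\frac12,1)$, so that
$(\mu_0,\mu_1,\mu_2)=(-\frac12,-\frac12,4)$. By \eqref{odd-eq}, up to
$O(\zeta^2)$,
\[ Z_1=-2Z_0,\qquad Z_2=4Z_0,\qquad 4Z_3=Z_2-3/Z_2. \]
Therefore
\[ \phi=\zeta+\tfrac{3}{16}\zeta^3+O(\zeta^4),\qquad
   J=\bigl(1-\tfrac\zeta2\bigr)\bigl(1+\tfrac\zeta4\bigr)^2+O(\zeta^3)
    =1-\tfrac{3}{16}\zeta^2+O(\zeta^3). \]
The coefficient of $\zeta^2$ in \eqref{hol-eq} gives $e\equiv\ell \bmod p$. Since
$e\in\{0,1\}$ and $p\nmid\ell$, it follows that
\begin{equation}\label{ell-eq}
\ell\equiv1\pmod p.
\end{equation}

\noindent\textit{Second orbit.}
Take $c_i=\varepsilon\omega^i$, where $\varepsilon^3=-\frac12$ and $\omega$ is a
primitive cube root of unity. All $\mu_i$ equal $1$, and \eqref{odd-eq} becomes
\[ Z_{i+1}=Z_i+\frac32c_i+\frac{2c_i+c_i^2}{4(Z_i+c_i)}
   +\frac{4c_i+3c_i^2+c_i^3}{8}\,\zeta^2+O(\zeta^3). \]
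Because $1+\omega+\omega^2=0$, the quantity $Z_i+c_i+\frac\omega2c_i$ is
independent of $i$ up to $O(\zeta)$. Let $Z$ be its value for $i=0$. Then
\[ \frac{1}{Z_i+c_i}=\frac1Z+\frac{\omega c_i}{2}\,\zeta^2+O(\zeta^3). \]
Sum over $i$, using $\sum c_i=\sum c_i^2=0$ and $\sum c_i^3=-\frac32$:
\[ Z_3=Z_0-\tfrac{3}{16}(1+\omega)\zeta^2+O(\zeta^3)
      =Z_0+\tfrac{3}{16}\omega^2\zeta^2+O(\zeta^3). \]
This determines $\phi$, and then \eqref{der-eq} determines $J$:
\[ \phi=\zeta-\tfrac{3}{16}\omega^2\zeta^4+O(\zeta^5),\qquad
   J=1+\tfrac14\omega^2\zeta^3+O(\zeta^4). \]
The coefficient of $\zeta^3$ in \eqref{hol-eq} gives $3e\equiv4\ell \bmod p$. By
\eqref{ell-eq} this means $3e\equiv4$, which is false for $e=0$ and for $e=1$.

\subsection{Characteristic two}

\noindent
Here $r=4$, and a general orbit from Lemma~\ref{three-lem} is used. For any such
orbit put
\[ \tau_0=v_0v_1c_2^4,\qquad \tau_1=c_0^4,\qquad \tau_2=v_0c_1^4,\qquad
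   \delta_i=\tau_i/c_i. \]
By that lemma, $\mu_i=\delta_{i+1}/\delta_i$. From $c_i^4=v_ic_i+v_i+1$ and
\eqref{three-eq} one gets $\tau_0+\tau_1+\tau_2=0$. Set
\[ \alpha_i=(\delta_i+\tau_i)^3+\delta_{i+1}^3,\qquad
   \beta_i=(\delta_i+\tau_i+\delta_{i+1})^4, \]
so that $\sum\beta_i=0$. The partial sums $t_i=\tau_0+\dots+\tau_i$ are
$(t_0,t_1,t_2)=(\tau_0,\tau_2,0)$. Finally let
\[ \alpha=\sum\alpha_i,\qquad \beta=\sum\alpha_it_i,\qquad
   \gamma=\sum(\alpha_it_i^2+\beta_it_i). \]

\noindent\textit{Claim 1.}
If \eqref{hol-eq} holds with $\ell$ odd, then $\beta^2+\alpha\gamma=0$.
\begin{proof}
Put $U_i=\delta_i/\zeta_i$ and $Y_i=U_i+\tau_i$, and use the rescaled coordinate
$z=1/U_0$. By \eqref{even-eq},
\[ U_{i+1}=Y_i(1+f_i),\qquad f_i=\alpha_iY_i^{-3}+\beta_iY_i^{-4}+O(z^6). \]
Hence $Y_i=z^{-1}+t_i+O(z^2)$, and so
\begin{align*}
f_i&=\alpha_iz^3+(\alpha_it_i+\beta_i)z^4+O(z^6),\\
Y_if_i&=\alpha_iz^2+\beta_iz^3+(\alpha_it_i^2+\beta_it_i)z^4+O(z^5).
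\end{align*}
Now $U_3=U_0+\sum Y_if_i$ and $J=\prod Y_i/U_i=(U_3/U_0)\prod(1+f_i)^{-1}$.
In the coordinate $z$ this yields
\[ \phi=z\bigl(1+\alpha z^3+\gamma z^5+O(z^6)\bigr),\qquad
   J=1+\beta z^4+\gamma z^5+O(z^6). \]
Up to a constant factor, $h=z^eu$ with $u=1+u_1z+\cdots$. In characteristic two,
$u'/u=u_1+u_1^2z+O(z^2)$. Therefore
\[ \frac{h(\phi)}{h}=1+e\alpha z^3+u_1\alpha z^4+(e\gamma+u_1^2\alpha)z^5+O(z^6). \]
So \eqref{hol-eq} gives $e\alpha=0$, $\beta=u_1\alpha$ and
$\gamma=e\gamma+u_1^2\alpha$. Multiplying the last equation by $\alpha$ proves the
claim.
\end{proof}

\noindent\textit{Claim 2.}
There is an orbit with $\beta^2+\alpha\gamma\neq0$.
\begin{proof}
Consider all solutions of \eqref{three-eq}, allowing $c_i=0$. They are cut out by
one equation on the surface $w_0w_1w_2=1-1/b$. The solutions with $c_0=0$ are
given by $c_1^5=1/b$. There are exactly five of them, so one has
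$w_1\notin\F_4$. At this point also $w_2\notin\F_4$. Hence $c_1c_2\neq0$ and
$v_2\neq1$ there. Choose a branch of the solution curve through this point. On
it, $c_0$ is not identically zero.

On this branch $T=\delta_0$ has a pole. The functions $\tau_0,\tau_2,\delta_2$ are
units, and $\tau_1,\delta_1$ vanish at the point. Put $V=T+\tau_0$ and
\[ \rho=\delta_1^3(1+v_1)+\delta_2^3(1+v_2), \]
which is a unit. Since $\delta_i+\tau_i=\delta_iw_i$, the definitions give
\[ \alpha=\tau_0(V^2+VT+T^2)+\rho,\qquad \beta=\tau_0V^3+O(1),\qquad
   \gamma=\tau_0V^3T+O(1). \]
Consequently
\[ \beta^2+\alpha\gamma=\tau_0^2V^3(V+T)^3+\rho\,\tau_0V^3T+O(T^2)
   =\rho\,\tau_0\,T^4+O(T^3). \]
So this function has a pole. A general point of the component containing the
branch has $c_0c_1c_2\neq0$ and $\beta^2+\alpha\gamma\neq0$.
\end{proof}

\noindent
The two claims give the contradiction for $p=2$. This completes the proof of
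Theorem~\ref{curves-thm}.

\subsection{Mumford's example over finite fields}\label{end-ssec}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
Take $X$ as in Theorem~\ref{curves-thm}. Suppose that $G\in|jL|$ for some
$j\geq1$. Since $L$ is nef and $L.G=0$, the divisor $G$ is supported on $D$. Then
$M.G=0$, which contradicts $L.M>0$. So no positive multiple of $L$ has a section.

Let $\widetilde X$ be the minimal resolution of $X$, and let $\widetilde L$ be
the pull back of $L$. It is nef. As $X$ is normal, its powers have the same
sections as those of $L$. The pair is defined over $\F_p(b)$. This proves (i).

For (ii), recall that a nef and big line bundle on a projective surface over
$\Fb$ is semiample \cite{Art62,Kee99}. This applies to $L+M$ and to $2L+M$. Both
have degree zero exactly on the components of $D$. So they define the same
birational contraction $\psi:X\to\overline X$ onto a normal projective surface,
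and sufficiently divisible multiples of both are pull backs from $\overline X$.
Taking the difference gives $jL=\psi^*\overline L$ for some $j\geq1$ and some
line bundle $\overline L$. Then $\overline L^2=0$. Every curve on $\overline X$ is
the image of a curve not contained in $D$, so it has positive
$\overline L$-degree.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{bir-cor}]
Write the function field of the given surface as a finite extension of $k(x,y)$,
and let $X'$ be the normalization of $\overline X$ in it. The map
$X'\to\overline X$ is finite, so the pull back $L'$ of $\overline L$ is strictly
nef with $L'^2=0$. In particular $L'$ is not ample, and no positive power of it
has a section. Now pull $L'$ back to a resolution of $X'$.
\end{proof}

\appendix

\section{Power series expansions}

\noindent
The index $i$ is dropped from $c_i$, $w_i$ and $\mu_i$ in \eqref{phi-eq}. Note
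that $1/\eta=1/\zeta+c$.

\begin{lem}
Let $p$ be odd. Then
\begin{equation}\label{odd-eq}
\frac{\mu}{\phi_i}=\frac1\zeta+c+\frac{w-\mu}{2}+\frac{w^2-\mu^2}{4}\,\eta
 +\frac{w^3+\mu^2w-2\mu^3}{8}\,\eta^2+O(\eta^3).
\end{equation}
The holonomy of an orbit with $\phi'(0)=1$ satisfies
\begin{equation}\label{der-eq}
(1-\phi)\,\phi'=(1-\zeta)\,J^{-3}.
\end{equation}
\end{lem}
\begin{proof}
For $d=2$, equation \eqref{phi-eq} says that $\phi_i-\frac12\phi_i^2=s$, where
$s=\mu\eta(1-\frac12w\eta)$. Hence
\[ \frac1{\phi_i}=\frac{1+\sqrt{1-2s}}{2s}
   =\frac1s-\frac12-\frac s4-\frac{s^2}{4}+O(s^3). \]
Substituting $\mu/s=\eta^{-1}+\frac12w+\frac14w^2\eta+\frac18w^3\eta^2+O(\eta^3)$
gives \eqref{odd-eq}.

Next, $1-w\eta=(1-\zeta)/(1+c\zeta)$ and $d\eta/d\zeta=(1+c\zeta)^{-2}$. So
differentiating the quadratic equation gives
\[ (1-\phi_i)\,\phi_i'=\mu\,(1-\zeta)(1+c\zeta)^{-3}. \]
The chain rule now yields \eqref{der-eq}.
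\end{proof}

\begin{lem}
Let $p=2$. Then
\begin{equation}\label{even-eq}
\frac{\mu}{\phi_i}=\frac1\eta
\Bigl(1+(w^3+\mu^3)\eta^3+(w+\mu)^4\eta^4+O(\eta^6)\Bigr).
\end{equation}
\end{lem}
\begin{proof}
For $d=5$, equation \eqref{phi-eq} reads
$\phi_i+\phi_i^4+\phi_i^5=\mu(\eta+w^3\eta^4+w^4\eta^5)$. Thus
$\phi_i=\mu\eta+O(\eta^4)$. Substituting this into the fourth and fifth powers
gives
\[ \phi_i=\mu\eta\bigl(1+(w^3+\mu^3)\eta^3+(w+\mu)^4\eta^4+O(\eta^6)\bigr). \]
The last factor is its own inverse modulo $\eta^6$.
\end{proof}

\end{document}
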